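\documentclass[a4paper,12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1.~}}
\DeclareMathOperator{\dv}{div}

\title{High moments of the stochastic heat equation with complex noise and a Dyson formula for the delta Bose gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
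We find the exact high moment asymptotics of the stochastic heat equation on $\R$ driven by a complex space-time white noise with independent real and imaginary parts. For purely imaginary noise, $\log\E|u(t,x)|^p$ grows like $p^{5/3}$ with an explicit constant, whereas it grows like $p^3$ for real noise. One formula, uniform in the coupling constants, covers both laws and the crossover between them. It follows from an analogue of Dyson's $N^{7/5}$ formula for a one-dimensional gas of positive and negative charges with contact interactions. We deduce the upper tail and the almost sure spatial growth of the solution with imaginary noise.
\end{abstract}

\section{Introduction}

We study the equation
\begin{equation}\label{E:SHE}
\begin{cases}
\displaystyle\Big(\frac{\partial}{\partial t}-\frac12\frac{\partial^2}{\partial x^2}\Big)u(t,x)=u(t,x)\big(\alpha\dot W_1(t,x)+i\beta\dot W_2(t,x)\big), & x\in\R,\ t>0,\\
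u(0,\cdot)=1,
\end{cases}
\end{equation}
where $\dot W_1,\dot W_2$ are independent real space-time white noises, and $\alpha,\beta\ge0$ are not both zero. In the It\^o--Walsh sense it has a unique mild solution, which is continuous, stationary in $x$, and has mean one. The solution is the partition function of a directed polymer whose paths collect a random phase as well as a random weight. Such models describe interference in disordered media; see \cite{Zhang,BG}, and \cite{DES} for the model on a tree.

Write $u_{1}=u$ and $u_{-1}=\bar u$. For signs $e=(e_1,\dots,e_n)\in\{\pm1\}^n$, the correlation functions have the Feynman--Kac representation
\begin{equation}\label{E:FK}
\E\Big[\prod_{j=1}^n u_{e_j}(t,x_j)\Big]=\E_{\mathbf x}\big[e^{A_t}\big],\qquad
A_t=\sum_{j<k}(\alpha^2-\beta^2e_je_k)\int_0^t\delta(B^j_s-B^k_s)\,\ud s,
\end{equation}
where the $B^j$ are independent Brownian motions started at $x_j$. The corresponding operator on $L^2(\R^n)$ is
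\begin{equation}\label{E:H}
H_e=-\frac12\sum_{j=1}^n\frac{\partial^2}{\partial x_j^2}+\sum_{j<k}(\beta^2e_je_k-\alpha^2)\,\delta(x_j-x_k),
\end{equation}
with form domain $H^1(\R^n)$. Let $E(e)$ be the bottom of its spectrum. For even $p$, we write $E_p=E_p(\alpha,\beta)$ for $E(e)$ when $e$ has $p/2$ signs of each kind. This is the case that governs $\E|u(t,x)|^p$.

When $\beta=0$, the operator \eqref{E:H} is integrable, and McGuire \cite{McGuire} found that
\begin{equation}\label{E:McG}
E_p(\alpha,0)=-\alpha^4p(p^2-1)/24 .
\end{equation}
The resulting cubic growth of the moments is well understood; see \cite{Kardar,BC,Chen15}, and \cite{DT,GL} for moments of real order. It leads to spatial maxima of $\log u$ of order $(\log R)^{2/3}$ on $[-R,R]$; see \cite{CJK,Chen16}.

When $\alpha=0$, like charges repel and opposite charges attract with the same strength. The Bethe ansatz is not available, and the mean-field energy, which produces the $p^3$ law, cancels. For the growth rate of the $p$-th moment, the second moment gives a lower bound linear in $p$, and Burkholder's inequality gives an upper bound of order $p^3$. To our knowledge, not even the exponent has been established rigorously.

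There is a prediction from the physics of Bose mixtures. Using Bogoliubov's approximation and a local density approximation, Petrov and Astrakharchik \cite{PA} argued that near this cancellation the ground state is a droplet bound by the second-order, or Lee--Huang--Yang, energy; see also \cite{AM}. The closest theorem we know concerns Coulomb forces in $\R^3$. There Dyson \cite{Dyson} conjectured a formula $-CN^{7/5}$ for the energy of $N$ charged bosons. Conlon, Lieb and Yau \cite{CLY} proved the matching order of magnitude in the lower bound, and Lieb and Solovej \cite{LS} and Solovej \cite{Sol} proved the formula.

Our first aim is to prove that the functional of \cite{PA} gives the asymptotics of $E_p$, uniformly in $\alpha$ and $\beta$. Our second aim is to draw the consequences for \eqref{E:SHE}.

The upper bound on $E_p$ uses a Bogoliubov trial state, as in \cite{Dyson,Sol}. For the lower bound we take from \cite{LS} the plan of separating a slowly varying gradient energy from a local correlation energy, but we carry it out differently. We complete a square with two vector fields, in the classical manner of Barta's inequality. The first field depends on the numbers of particles in adjacent short intervals and produces the gradient term. The second depends on the Fourier modes of the charge in each interval, which are collective variables as in \cite{BZ}, and produces the Lee--Huang--Yang term.

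The results are stated in Section \ref{S:Main}. In Section \ref{S:Mom} we derive the moment asymptotics, Theorem \ref{T:Mom}, from the energy asymptotics, Theorem \ref{T:Energy}. The latter is proved in Section \ref{S:Energy}. Section \ref{S:Tail} treats the tail and the spatial maxima.

The letter $C$ denotes an absolute constant that may change from line to line, unless a dependence is indicated. We set $c_0=2/(3\pi)$.

\section{Main Results}\label{S:Main}

\subsection{Ground state energy and moments}

For $p>0$ and $\kappa,c\ge0$, not both zero, define
\begin{equation}\label{E:Gamma}
\Gamma(p;\kappa,c)=\sup\Big\{\int_\R\Big(\frac\kappa2\phi^4+c|\phi|^3-\frac12(\phi')^2\Big)\ud x:\ \phi\in H^1(\R),\ \int_\R\phi^2\,\ud x\le p\Big\},
\end{equation}
and put $\Gamma_{\alpha,\beta}(p)=\Gamma(p;\alpha^2,c_0\beta^3)$.

\begin{theorem}\label{T:Energy}
As $p\to\infty$ through even integers,
\[
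\sup_{(\alpha,\beta)\ne(0,0)}\left|\frac{E_p(\alpha,\beta)}{\Gamma_{\alpha,\beta}(p)}+1\right|\longrightarrow0 .
\]
\end{theorem}

\begin{theorem}\label{T:Mom}
Let $u$ solve \eqref{E:SHE}, and let $t_0>0$. As $p\to\infty$ through real values,
\[
\frac{\log\E|u(t,x)|^p}{t\,\Gamma_{\alpha,\beta}(p)}\longrightarrow1,
\]
uniformly over all $\alpha,\beta,t,x$ with $(\alpha^2+\beta^2)^2t\ge t_0$. For each even $p$, the Lyapunov exponent $\lim_{t\to\infty}t^{-1}\log\E|u(t,x)|^p$ exists and equals $-E_p$.
\end{theorem}

The variational problem can be solved in closed form.

\begin{lemma}\label{L:Gamma}
The function $\Gamma(p;\kappa,c)$ is continuous in $(\kappa,c)$, and
\[
\Gamma(p;\kappa,0)=\frac{\kappa^2p^3}{24},\qquad
\Gamma(p;0,c)=\frac35\Big(\frac{3c^2}{4\sqrt2}\Big)^{2/3}p^{5/3}.
\]
If $\kappa,c>0$, and $w>0$ solves $w-\arctan w=\kappa^{3/2}p/(2c)$, then
\[
\Gamma(p;\kappa,c)=\frac{c^3}{\kappa^{5/2}}\Big(\frac{w^3}{3}-w+\arctan w\Big).
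\]
\end{lemma}

\begin{proof}
For $\mu>0$ let $U_\mu(z)=2\mu z^2-2cz^3-\kappa z^4$. Let $z_\mu$ be its positive zero, and set $S(\mu)=2\int_0^{z_\mu}U_\mu^{1/2}\,\ud z$. It suffices to consider nonzero $\phi\ge0$. Choose $\mu$ such that $z_\mu=\max\phi$. The integral in \eqref{E:Gamma} then equals
\[
\mu\int\phi^2-\frac12\int\big((\phi')^2+U_\mu(\phi)\big)\le\mu p-\int|\phi'|\,U_\mu(\phi)^{1/2}\le\mu p-S(\mu).
\]
The even decaying solution of $(\phi')^2=U_\mu(\phi)$ with $\phi(0)=z_\mu$ has
\[
\int\phi^2=2\int_0^{z_\mu}\frac{z\,\ud z}{\sqrt{2\mu-2cz-\kappa z^2}}=S'(\mu),
\]
and it gives equality when $S'(\mu)=p$. For $\kappa,c>0$ we compute $S'(\mu)=2c\kappa^{-3/2}(w-\arctan w)$ with $w=\sqrt{2\mu\kappa}/c$. The values for $c=0$ and for $\kappa=0$ are $2\sqrt{2\mu}/\kappa$ and $4\sqrt2\mu^{3/2}/(3c^2)$, respectively. In each case $S'$ increases from $0$ to $\infty$. Hence
\[
\Gamma(p;\kappa,c)=\max_{\mu>0}\big(\mu p-S(\mu)\big)=\int_0^p(S')^{-1}(v)\,\ud v .
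\]
This gives the formulas, and continuity is read off from them.
\end{proof}

Rescaling $\phi$ in \eqref{E:Gamma} gives, whenever the denominators are nonzero,
\begin{equation}\label{E:Scale}
\Gamma_{\alpha,\beta}(p)=\beta^4p^{5/3}\,\Gamma\Big(1;\frac{\alpha^2p^{2/3}}{\beta^2},c_0\Big)=\alpha^4p^3\,\Gamma\Big(1;1,\frac{c_0\beta^3}{\alpha^3p}\Big).
\end{equation}
The substitution $\phi\mapsto s\phi(s\,\cdot)$ also gives
\begin{equation}\label{E:Reg}
\Gamma_{\alpha,\beta}(p)\le\Gamma_{\alpha,\beta}(sp)\le s^3\,\Gamma_{\alpha,\beta}(p),\qquad s\ge1 .
\end{equation}

\begin{example}[Imaginary noise]
When $\alpha=0$, for every $t>0$,
\begin{equation}\label{E:53}
\lim_{p\to\infty}\frac{\log\E|u(t,x)|^p}{t\,p^{5/3}}=-\lim_{\substack{p\to\infty\\ p\text{ even}}}\frac{E_p(0,\beta)}{p^{5/3}}=\frac{3\beta^4}{5(18\pi^4)^{1/3}} .
\end{equation}
\end{example}

\begin{example}[Crossover]
When $\beta=0$, we recover the law $\alpha^4p^3t/24$ of \cite{Chen15}. For $\alpha,\beta>0$, \eqref{E:Scale} shows that this law holds when $p$ is large compared with $(\beta/\alpha)^3$, while \eqref{E:53} holds when $1\ll p\ll(\beta/\alpha)^3$. Lemma \ref{L:Gamma} describes the whole range in between.
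\end{example}

\subsection{Tail and spatial growth for imaginary noise}

\begin{theorem}\label{T:Tail}
Let $\alpha=0$ and $t>0$, and put $I=\dfrac{6\sqrt2\,\pi^2}{5\beta^6t^{3/2}}$. Then
\begin{equation}\label{E:Tail}
\lim_{s\to\infty}s^{-5/2}\log\PP\big(|u(t,x)|\ge e^s\big)=-I,
\end{equation}
and almost surely
\begin{equation}\label{E:Max}
\lim_{R\to\infty}(\log R)^{-2/5}\log\max_{|x|\le R}|u(t,x)|=I^{-2/5}.
\end{equation}
\end{theorem}

\begin{remark}
For real noise, the exponents corresponding to $5/2$ and $2/5$ are $3/2$ and $2/3$; see \cite{CJK,Chen16}.
\end{remark}

\section{Proof of Theorem \ref{T:Mom}}\label{S:Mom}

For real noise, \eqref{E:FK} is proved in \cite{BC,HN}, and the argument carries over as follows. Mollify the noise in space and call the solution $u^\varepsilon$. The Feynman--Kac formula for $u^\varepsilon$ and a Gaussian integration give \eqref{E:FK} with $\delta$ mollified. The chaos components of $u^\varepsilon-u$ have the same $L^2$ norms as for a real noise of intensity $\alpha^2+\beta^2$. By hypercontractivity, $u^\varepsilon\to u$ in every $L^q(\Omega)$. On the right side, the additive functionals converge in probability and have uniformly bounded exponential moments of every order, so we may pass to the limit.

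We also use the formula $e^{-tH_e}f(\mathbf x)=\E_{\mathbf x}[e^{A_t}f(B_t)]$, which holds for perturbations by signed measures of Kato class \cite{AlMa}. Multiplying $(\alpha,\beta)$ by $\sigma$ multiplies $E(e)$ and $\Gamma_{\alpha,\beta}$ by $\sigma^4$, and replaces $u(t,x)$ in law by $u(\sigma^4t,\sigma^2x)$.

\begin{lemma}\label{L:Spec}
Let $p$ be even and $e\in\{\pm1\}^n$.
\begin{enumerate}
\item[(1)] If $\alpha^2+\beta^2=1$ and $t\ge p^{-4}$, then
\[
0\le\log\E|u(t,0)|^p+tE_p\le Cp\log\big(p(2+t)\big).
\]
\item[(2)] We have $-(\alpha^2+\beta^2)^2n^4/8\le E(e)\le0$. If $n\le p$, then $E(e)\ge E_p$.
\end{enumerate}
\end{lemma}

\begin{proof}
By scaling, assume $\alpha^2+\beta^2=1$ throughout. Spreading the particles over long disjoint intervals shows that $E(e)\le0$.

By \cite[Corollary 2.6]{CHN}, the local time of a standard Brownian motion at any level satisfies $\E e^{\lambda L^x_t}\le2e^{\lambda^2t/2}+1$ for $\lambda\ge0$. Each integral in $A_t$ has the law of $\frac12L^x_{2t}$ for some $x$, and each coefficient is at most $1$. H\"older's inequality over the pairs $j<k$ therefore gives
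\begin{equation}\label{E:Crude}
\sup_{\mathbf x}\E_{\mathbf x}\big[e^{2A_t}\big]\le3e^{n^4t/4}.
\end{equation}
The operator $e^{-tH_e}$ is symmetric and positivity preserving. By the Schur test, \eqref{E:FK} and H\"older's inequality,
\begin{equation}\label{E:Schur}
e^{-tE(e)}\le\sup_{\mathbf x}\E_{\mathbf x}\big[e^{A_t}\big]\le\E|u(t,0)|^n .
\end{equation}
This proves the left inequality in (1). Together with \eqref{E:Crude} and $t\to\infty$, it also proves $E(e)\ge-n^4/8$.

Now take $n=p$ with $p/2$ signs of each kind. Let $s=p^{-4}$, and let $\chi$ be the indicator of $[-p^2t,p^2t]^p$. By \eqref{E:Crude} and the Cauchy--Schwarz inequality,
\[
\E_0\big[e^{A_t}(1-\chi(B_t))\big]\le\big(3e^{p^4t/4}\cdot2pe^{-p^4t/2}\big)^{1/2}\le\sqrt{6p}.
\]
In the same way, $|e^{-sH_e}f(0)|\le2(2\pi s)^{-p/4}\|f\|_{L^2}$. Taking $f=e^{-(t-s)H_e}\chi$ and using $E_p\le0$, we obtain
\[
\E|u(t,0)|^p\le2p^p(2p^2t)^{p/2}e^{-tE_p}+\sqrt{6p}.
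\]
This proves (1).

Finally, $\E|u(t,0)|\ge1$, so $\E|u(t,0)|^q$ is nondecreasing in $q\ge1$. For $n\le p$, combine \eqref{E:Schur} with (1) and let $t\to\infty$ to get $E(e)\ge E_p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Mom}]
We may assume $\alpha^2+\beta^2=1$. The statement about the Lyapunov exponent follows from Lemma \ref{L:Spec}(1). For $p\ge1$,
\[
\Gamma_{\alpha,\beta}(p)\ge\max\big(\Gamma(p;\alpha^2,0),\Gamma(p;0,c_0\beta^3)\big)\ge p^{5/3}/C,
\]
where a term with both parameters zero is omitted. Thus the error in Lemma \ref{L:Spec}(1) is $o(t\,\Gamma_{\alpha,\beta}(p))$, uniformly for $t\ge t_0$. Theorem \ref{T:Energy} now gives the claim along even $p$. Monotonicity of the moments in $p$ and \eqref{E:Reg} extend it to real $p$.
\end{proof}

\section{Proof of Theorem \ref{T:Energy}}\label{S:Energy}

The main task is to show that, for each fixed $\theta\ge0$,
\begin{equation}\label{E:Goal}
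\lim_{p\to\infty}p^{-5/3}E_p(\sqrt\kappa,1)=-\Gamma(1;\theta,c_0),\qquad\text{where }\kappa=\theta p^{-2/3}.
\end{equation}
Both bounds involve the function
\begin{equation}\label{E:J}
J(q,\nu)=\frac18\Big(\sqrt{q^2+4\nu}-q\Big)^2,\qquad\frac1\pi\int_0^\infty J(q,\nu)\,\ud q=c_0\nu^{3/2}.
\end{equation}
It is nonincreasing in $q\ge0$. The integral is computed by setting $q=2\sqrt\nu\sinh s$.

\subsection{Estimates in a single interval}

In this subsection, $\psi\in C^1([0,1]^M)$ is real with $\|\psi\|=1$, where $\|\cdot\|$ is the $L^2$ norm. No boundary condition is imposed. For arbitrary signs $e_1,\dots,e_M$, write
\[
\av F=\int F\psi^2,\qquad T=\frac12\sum_j\|\partial_j\psi\|^2,\qquad V_e=\sum_{j<k}e_je_k\av{\delta(x_j-x_k)} .
\]
We write $V_+$ for $V_e$ with all signs equal to $1$. The estimates below extend by homogeneity to unnormalized $\psi$. They may therefore be applied to some of the variables, with the others fixed, and then integrated.

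\begin{lemma}\label{L:Fluct}
Let $f$ be bounded with $\int_0^1f=0$, and let $S=\sum_je_jf(x_j)$. Then
\[
|\av S|\le C\|f\|\sqrt{MT},\qquad\av{S^2}\le C\|f\|^2M(1+T).
\]
\end{lemma}

\begin{proof}
Assume $\|f\|=1$. The primitive $x\mapsto\int_0^xf$ vanishes at both endpoints and is bounded by $1$ in absolute value. If $G$ does not depend on $x_j$, integration by parts gives
\begin{equation}\label{E:IBP}
|\av{f(x_j)G}|\le2\|G\psi\|\,\|\partial_j\psi\| .
\end{equation}
Taking $G=1$ and summing over $j$ proves the first bound.

For the second, let $d=\sum_j\av{f(x_j)^2}$. Since $\sup v^2\le2\|v\|^2+\|v'\|^2$ for $v\in H^1(0,1)$, we have $d\le2M+2T$. Apply \eqref{E:IBP} with $G=S_j:=S-e_jf(x_j)$, and note that $\sum_j\|S_j\psi\|^2\le2M\av{S^2}+2d$. This yields
\begin{align*}
\av{S^2}=d+\sum_je_j\av{f(x_j)S_j}&\le d+4\sqrt{T\big(M\av{S^2}+d\big)}\\
&\le d+\frac12\Big(\av{S^2}+\frac dM\Big)+8MT .
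\end{align*}
Hence $\av{S^2}\le3d+16MT$.
\end{proof}

Let $\chi_0=1$ and $\chi_m(x)=\sqrt2\cos(\pi mx)$ for $m\ge1$. For an integer $N\ge0$, define
\[
V_e^N=\sum_{j<k}e_je_k\sum_{m=0}^N\av{\chi_m(x_j)\chi_m(x_k)} .
\]

\begin{lemma}\label{L:High}
We have $|V_e-V_e^N|\le C(N+1)^{-1/2}M\sqrt{T(1+T)}$.
\end{lemma}

\begin{proof}
Set
\[
w(x,y)=1_{\{y<x\}}-\sum_{m=0}^N\chi_m(y)\int_0^x\chi_m .
\]
Then $w(0,y)=w(1,y)=0$ for $0<y<1$, and $\partial_xw=\delta(x-y)-\sum_{m\le N}\chi_m(x)\chi_m(y)$. Integration by parts gives
\[
V_e-V_e^N=-\sum_je_j\int G_j\psi\,\partial_j\psi,\qquad G_j=\sum_{k\ne j}e_kw(x_j,x_k).
\]
The function $w(x,\cdot)$ is the projection of $1_{[0,x]}$ onto the modes $m>N$. So it has mean zero, and $\|w(x,\cdot)\|^2\le C/(N+1)$. Apply Lemma \ref{L:Fluct} with $x_j$ fixed and integrate in $x_j$. This gives $\|G_j\psi\|^2\le CM(1+T)/(N+1)$. Since $\sum_j\|\partial_j\psi\|\le\sqrt{2MT}$, the lemma follows.
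\end{proof}

\begin{lemma}\label{L:Rough}
There is an absolute constant $c_1>0$ such that, for $0<\eta\le1$, $g\ge0$ and $\lambda=gM$,
\begin{align}
\eta T+gV_e&\ge-\lambda/2-C\lambda^2/\eta,\label{E:R1}\\
\eta T-gV_+&\ge-gM^2/2-C\lambda^2/\eta\qquad\text{if }\lambda\le c_1\eta.\label{E:R2}
\end{align}
\end{lemma}

\begin{proof}
If $\lambda\le c_1\eta$ with $c_1$ small, Lemma \ref{L:High} with $N=0$ gives
\[
g|V_e-V_e^0|\le C\lambda(T+\sqrt T)\le\eta T+C\lambda^2/\eta .
\]
Since $V_e^0=\frac12\big((\sum_je_j)^2-M\big)$, both inequalities follow in this range.

For larger $\lambda$, cut $[0,1]$ into $n=\lceil\lambda/(c_1\eta)\rceil$ equal intervals, and cut $[0,1]^M$ accordingly into cubes. Particles in different intervals do not interact. On a cube with $M_i$ particles in the $i$-th interval, rescaling that interval to unit length produces the coupling $g/n$ and an overall factor $n^2$. As $gM_i/n\le c_1\eta$, the first case gives the lower bound
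\[
-\sum_i\Big(\frac{ngM_i}2+\frac{Cg^2M_i^2}\eta\Big)\ge-\frac{n\lambda}2-\frac{C\lambda^2}\eta .
\]
Now use $n\le1+\lambda/(c_1\eta)$.
\end{proof}

The next lemma is a one-sided form of Bogoliubov's approximation in the mean-field limit; compare \cite{Sei}. It allows a small drift $b$ in the kinetic energy.

\begin{lemma}\label{L:Bog}
Given $\eta\in(0,1]$, $\tau\in[1/2,1]$ and $\lambda_*>0$, there is $\delta_*>0$ with the following property. Suppose $0<g\le\delta_*$, $\lambda=gM\le\lambda_*$, and $b$ is continuous on $[0,1]$ with $|b|\le\delta_*$. Then
\begin{equation}\label{E:Bog}
\frac\tau2\sum_j\big\|(\partial_j+b(x_j))\psi\big\|^2+\eta T+gV_e\ge-c_0\tau^{-1/2}\lambda^{3/2}-\lambda .
\end{equation}
\end{lemma}

\begin{proof}
Fix $N\ge1$, to be chosen later. Constants $C'$ may depend on $N$ and $\lambda_*$. Define
\[
y_m=M^{-1/2}\sum_je_j\chi_m(x_j),\qquad m\ge0 .
\]
The variable $y_0$ is constant. For $m\ge1$, Lemma \ref{L:Fluct} gives $\av{y_m^2}\le C(1+T)$.

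Let $\omega_m>0$ solve $\tau\pi^2m^2(\omega_m+\omega_m^2)=\lambda$; in particular $\omega_m\le\lambda$. Let $R=M^{1/8}$ and $\zeta(y)=\max(-R,\min(y,R))$, and define
\[
F=\sum_{m=1}^N\omega_m\zeta(y_m)\nabla y_m,\qquad\mathbf b=\big(b(x_1),\dots,b(x_M)\big).
\]
The field $F$ is Lipschitz, and its normal component vanishes on the boundary of $[0,1]^M$. Expanding $\|(\nabla+\mathbf b+F)\psi\|^2\ge0$ and integrating by parts, we find
\begin{equation}\label{E:Barta}
\|(\nabla+\mathbf b)\psi\|^2\ge\av{\dv F-|F|^2-2F\cdot\mathbf b}.
\end{equation}

For $1\le m,n\le N$, we have $\Delta y_m=-\pi^2m^2y_m$ and
\[
\nabla y_m\cdot\nabla y_n=\frac1M\sum_j\chi_m'(x_j)\chi_n'(x_j)=\pi^2m^21_{\{m=n\}}+\xi_{mn}.
\]
By Lemma \ref{L:Fluct}, $\av{|\xi_{mn}|}\le C'M^{-1/2}(1+T)$. Now use $|\zeta(y)|\le\min(|y|,R)$ and $1\ge\zeta'(y)\ge\max(0,1-y^2/R^2)$. Almost everywhere,
\[
\dv F-|F|^2\ge\sum_{m=1}^N\pi^2m^2\big[\omega_m-(\omega_m+\omega_m^2)y_m^2\big]-C'\lambda\Big(R^{-2}\sum_{m=1}^Ny_m^2+R^2\sum_{m,n}|\xi_{mn}|\Big).
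\]
Therefore
\begin{equation}\label{E:B1}
\frac\tau2\av{\dv F-|F|^2}\ge\sum_{m=1}^N\Big(\frac\tau2\pi^2m^2\omega_m-\frac\lambda2\av{y_m^2}\Big)-C'\lambda M^{-1/4}(1+T).
\end{equation}

Next, $\mathbf b\cdot\nabla y_m=M^{-1/2}\sum_je_j(b\chi_m')(x_j)$. Split $b\chi_m'$ into its mean and a function of mean zero. Lemma \ref{L:Fluct} gives $\av{(\mathbf b\cdot\nabla y_m)^2}\le C'\delta_*^2(y_0^2+1+T)$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{E:B2}
|\av{F\cdot\mathbf b}|\le C'\lambda\delta_*(1+T+y_0^2).
\end{equation}

Finally,
\[
gV_e^N=\frac\lambda2\sum_{m=0}^N\Big\langle y_m^2-\frac1M\sum_j\chi_m(x_j)^2\Big\rangle .
\]
Applying Lemma \ref{L:Fluct} to $\chi_m^2-1$, and then Lemma \ref{L:High}, we get
\begin{equation}\label{E:B3}
gV_e\ge\frac\lambda2\sum_{m=0}^N\big(\av{y_m^2}-1\big)-\lambda\big(CN^{-1/2}+C'M^{-1/2}\big)(1+T).
\end{equation}

Combine \eqref{E:Barta}--\eqref{E:B3}. The terms $\av{y_m^2}$ with $m\ge1$ cancel, and
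\[
\frac\lambda2-\frac\tau2\pi^2m^2\omega_m=\frac\tau2\pi^2m^2\omega_m^2=\tau J(\pi m,\lambda/\tau).
\]
With $\varepsilon=CN^{-1/2}+C'(M^{-1/4}+\delta_*)$, the left side of \eqref{E:Bog} is thus at least
\[
\eta T+\frac\lambda2(y_0^2-1)-\varepsilon\lambda(1+T+y_0^2)-\tau\sum_{m\ge1}J(\pi m,\lambda/\tau).
\]
By \eqref{E:J} and monotonicity, the last term is at most $c_0\tau^{-1/2}\lambda^{3/2}$ in absolute value. Choose $N$, and then $M_0$ and $\delta_*$, so that $\varepsilon\le\min(1/2,\eta/\lambda_*)$ for all $M\ge M_0$. This proves \eqref{E:Bog} for $M\ge M_0$.

If $M<M_0$, then $\lambda\le\delta_*M_0$. After decreasing $\delta_*$, \eqref{E:R1} gives $\eta T+gV_e\ge-\lambda$, which suffices.
\end{proof}

\subsection{Lower bound in (\ref{E:Goal})}

Fix $\eta\in(0,1/6]$ and $K\ge1$, and set
\[
\tau=1-3\eta,\qquad g=Kp^{-2/3},\qquad h=Kp^{-1/3},\qquad D=p^{2/3}.
\]
Here $o(1)$ refers to $p\to\infty$ with $\eta,K,\theta$ fixed. It is uniform in the test functions and cubes introduced below.

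Change the unit of length to $g$. Then $g^2E_p(\sqrt\kappa,1)$ is the infimum of
\begin{equation}\label{E:Form}
T+gV_e-\kappa gV_+
\end{equation}
over real normalized $\psi\in C_c^\infty(\R^p)$, where $T$, $V_e$ and $V_+$ are now integrals over $\R^p$. The relevant size of \eqref{E:Form} is $g^2p^{5/3}=h^2p$.

\step{1} We first pass to unit intervals. Let $I_k=[k,k+1)$, and define
\[
b(m,m')=(1-\eta)\frac{m-m'}{m+m'+1+D}.
\]
For each $j$, let $n_k^{(j)}$ be the number of indices $l\ne j$ with $x_l\in I_k$. With the other coordinates fixed, let $X_j$ be the continuous function of $x_j$ that is affine on each $I_k$ and equals $b(n_k^{(j)},n_{k+1}^{(j)})$ at $x_j=k+1$. Since $X_j$ is Lipschitz in $x_j$, integration by parts in that variable gives
\begin{equation}\label{E:Square}
T=\frac12\|(\nabla+X)\psi\|^2+\frac12\av{\dv X-|X|^2},\qquad\dv X:=\sum_j\partial_jX_j .
\end{equation}

Apply \eqref{E:Square} to the fraction $\tau$ of $T$, and partition $\R^p$ into cubes $Q=I_{k_1}\times\dots\times I_{k_p}$. Then \eqref{E:Form} is a weighted average of the quantities
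\begin{equation}\label{E:HQ}
\calH_Q=\frac\tau2\|(\nabla+X)\psi\|^2+\frac\tau2\av{\dv X-|X|^2}+3\eta T+gV_e-\kappa gV_+ ,
\end{equation}
in which all integrals are over $Q$ and $\psi$ is normalized on $Q$. It suffices to bound each $\calH_Q$ from below.

Fix $Q$, and let $M_k$ be the number of particles in $I_k$. Only particles in the same interval interact, so the preceding lemmas apply interval by interval. Put
\[
r_k=\frac{M_k}{hp},\qquad r_*=\max_kr_k,\qquad\calD=\frac1{4h}\sum_k\frac{(r_k-r_{k+1})^2}{r_k+r_{k+1}+1/K}.
\]
Note that
\begin{equation}\label{E:Units}
h\sum_kr_k=1,\qquad gM_k=K^2r_k,\qquad h^3p=K^3,\qquad D=hp/K .
\end{equation}
Since $\kappa gp\to0$, inequality \eqref{E:R2} applies with coupling $\kappa g$ for large $p$. It gives
\begin{equation}\label{E:Attr}
\eta T-\kappa gV_+\ge-h^2p\Big(\frac\theta2\,h\sum_kr_k^2+o(1)\Big).
\end{equation}

\step{2} We compute the contribution of $X$. Let $\Delta_k=M_k-M_{k+1}$ and $S_k=M_k+M_{k+1}+D$. Then
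\begin{equation}\label{E:Sums}
\sum_k\frac{\Delta_k^2}{S_k}=4h^2p\,\calD,\qquad\sum_k\frac{M_k+M_{k+1}}{S_k}\le\frac{2p}D=\frac{2h^2p}{K^2}.
\end{equation}
For $x_j=k+s\in I_k$ we have $X_j=(1-s)b_k^-+sb_k^+$, where
\[
b_k^+=(1-\eta)\frac{\Delta_k-1}{S_k},\qquad b_{k+1}^-=(1-\eta)\frac{\Delta_k+1}{S_k}.
\]
Define $Y=\sum_kM_k\big((b_k^-)^2+(b_k^+)^2\big)$. We have the identities
\begin{align*}
M_k(\Delta_k-1)-M_{k+1}(\Delta_k+1)&=\Delta_k^2-(M_k+M_{k+1}),\\
M_k(\Delta_k-1)^2+M_{k+1}(\Delta_k+1)^2&=(M_k+M_{k+1})(\Delta_k^2+1)-2\Delta_k^2 .
\end{align*}
Since $\dv X=\sum_kM_k(b_k^+-b_k^-)$, these and \eqref{E:Sums} give
\begin{equation}\label{E:XY}
\dv X\ge h^2p\Big(4(1-\eta)\calD-\frac2{K^2}\Big),\qquad Y\le h^2p\Big(4(1-\eta)^2\calD+\frac2{K^2}\Big).
\end{equation}

\step{3} We associate a profile with $Q$. Put $z_k=r_k+1/(2K)$. Let $\phi$ be the piecewise affine function with
\[
\phi(kh)=\sqrt{z_k}-\sqrt{1/(2K)} .
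\]
It is nonnegative and compactly supported, and
\begin{equation}\label{E:phi}
0\le\sqrt{r_k}-\phi(kh)\le K^{-1/2},\qquad\int\phi^2\le h\sum_k\phi(kh)^2\le1 .
\end{equation}
For $z,z'>0$,
\[
(\sqrt z-\sqrt{z'})^2\le\frac{(z-z')^2}{z+z'}=2(\sqrt z-\sqrt{z'})^2\Big(1-\frac{(\sqrt z-\sqrt{z'})^2}{2(z+z')}\Big).
\]
Apply this to $z_k$ and $z_{k+1}$. The inequality gives $\int(\phi')^2\le4\calD$, and also $(\sqrt{z_k}-\sqrt{z_{k+1}})^2\le4h\calD$ for each $k$. As $z_k+z_{k+1}\ge1/K$, the identity then gives
\begin{equation}\label{E:Grad}
\calD\ge(1-2Kh\calD)\,\frac12\int(\phi')^2 .
\end{equation}
Moreover $\sup\phi^2\le\|\phi\|\,\|\phi'\|\le2\sqrt\calD$, so \eqref{E:phi} gives
\begin{equation}\label{E:rmax}
r_*\le4\sqrt\calD+2 .
\end{equation}

\step{4} Suppose that $\calD$ is large. Drop the first term of \eqref{E:HQ}, and use $|X|^2\le Y$ together with \eqref{E:XY}. Bound $\eta T+gV_e$ by \eqref{E:R1}, and the attraction by \eqref{E:Attr}. With \eqref{E:Units}, this gives
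\[
\frac{\calH_Q}{h^2p}\ge\frac\eta2\calD-\frac3K-\Big(\frac{CK}\eta+\frac\theta2\Big)r_*-o(1).
\]
By \eqref{E:rmax}, there is $\calD_0=\calD_0(\eta,K,\theta)$ such that $\calH_Q\ge0$ whenever $\calD>\calD_0$ and $p$ is large.

\step{5} Suppose now that $\calD\le\calD_0$. Then $gM_k\le\lambda_*:=K^2(4\sqrt{\calD_0}+2)$ for every $k$. Also, by \eqref{E:Sums},
\[
b_*:=\max_{k,\pm}|b_k^\pm|\le\Big(\frac{4h^2p\,\calD_0}D\Big)^{1/2}+\frac1D=\sqrt{4Kh\calD_0}+\frac1D=o(1).
\]
So for large $p$, Lemma \ref{L:Bog} applies in every occupied interval. Summing over $k$ and using \eqref{E:Units},
\begin{equation}\label{E:LHY}
\frac\tau2\|(\nabla+X)\psi\|^2+\eta T+gV_e\ge-h^2p\Big(c_0\tau^{-1/2}h\sum_kr_k^{3/2}+\frac1K\Big).
\end{equation}

We next improve the bound on $|X|^2$. By convexity of the square,
\[
|X|^2\le\frac Y2+\sum_k\big((b_k^+)^2-(b_k^-)^2\big)\sum_{j:\,x_j\in I_k}\Big(x_j-k-\frac12\Big).
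\]
Let $T_k$ be the kinetic energy of the particles in $I_k$. By the first bound in Lemma \ref{L:Fluct}, the mean of the $k$-th summand is at most
\[
C\big((b_k^+)^2+(b_k^-)^2\big)\sqrt{M_kT_k}\le\eta T_k+C\eta^{-1}b_*^2M_k\big((b_k^+)^2+(b_k^-)^2\big).
\]
Hence $\av{|X|^2}\le Y/2+\eta T+o(1)Y$. Put $\tau'=\tau(1-\eta^2)$. Since $2(1-\eta)-(1-\eta)^2=1-\eta^2$, \eqref{E:XY} gives
\begin{equation}\label{E:Sharp}
\frac\tau2\av{\dv X-|X|^2}+\eta T\ge h^2p\Big(\tau'\calD-\frac2{K^2}-o(1)\Big).
\end{equation}
Adding \eqref{E:Attr}, \eqref{E:LHY} and \eqref{E:Sharp}, we arrive at
\[
\frac{\calH_Q}{h^2p}\ge\tau'\calD-c_0\tau^{-1/2}h\sum_kr_k^{3/2}-\frac\theta2\,h\sum_kr_k^2-\frac3K-o(1).
\]

It remains to express this in terms of $\phi$. By \eqref{E:phi},
\[
r_k^2\le\phi(kh)^4+4K^{-1/2}r_k^{3/2},\qquad r_k^{3/2}\le\phi(kh)^3+3K^{-1/2}r_k .
\]
For $l=3,4$, the sum $h\sum_k\phi(kh)^l$ differs from $\int\phi^l$ by at most $h\int|(\phi^l)'|$. This is $o(1)$ because $\phi$ is bounded in $H^1(\R)$. Set $c'=c_0\tau^{-1/2}+2\theta K^{-1/2}$. Using \eqref{E:Grad} and $\int\phi^2\le1$,
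\begin{align*}
\frac{\calH_Q}{h^2p}&\ge\int\Big(\frac{\tau'}2(\phi')^2-c'\phi^3-\frac\theta2\phi^4\Big)-\frac{3c'}{\sqrt K}-\frac3K-o(1)\\
&\ge-\tau'\,\Gamma\Big(1;\frac\theta{\tau'},\frac{c'}{\tau'}\Big)-\frac{3c'}{\sqrt K}-\frac3K-o(1).
\end{align*}
By Step 4, the last bound holds for every cube, and hence for $p^{-5/3}E_p(\sqrt\kappa,1)$. Let $p\to\infty$, then $K\to\infty$, and then $\eta\to0$. Continuity of $\Gamma$ gives the lower bound in \eqref{E:Goal}.

\subsection{Upper bound in (\ref{E:Goal})}

We return to the original unit of length. Work in the bosonic Fock space over $L^2(\R)\oplus L^2(\R)$, with annihilation operators $a_\pm(x)$ for the two charges. Let $H$ act as $H_e$ on each sector with fixed numbers of positive and negative particles, and let $\calN$ be the total particle number.

Put $a=(a_++a_-)/\sqrt2$ and $d=(a_+-a_-)/\sqrt2$. The charge density is $a^*d+d^*a$, and the particle density is $a^*a+d^*d$. Therefore, as a quadratic form,
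\begin{align}
H={}&\frac12\int\big(\partial a^*\,\partial a+\partial d^*\,\partial d\big)+\frac12\int\big(a^{*2}d^2+2a^*d^*ad+d^{*2}a^2\big)\notag\\
&-\frac\kappa2\int\big(a^{*2}a^2+2a^*d^*ad+d^{*2}d^2\big).\label{E:Fock}
\end{align}

\step{1} We construct a trial state. Fix a nonnegative $\varphi\in C_c^\infty(\R)$ with $\int\varphi^2<1$, and an integer $K\ge1$. Keep $g=Kp^{-2/3}$ and $h=Kp^{-1/3}$, and put $\Phi(x)=p^{2/3}\varphi(p^{1/3}x)$.

There are $O(p^{1/3})$ intervals $[kg,(k+1)g]$ that meet the support of $\Phi$. On each of them take the functions
\[
v_{km}(x)=\sqrt{2/g}\,\sin\big(\pi m(x-kg)/g\big),\qquad1\le m\le K^2,
\]
extended by zero. These functions are orthonormal and belong to $H^1(\R)$. Let $d_{km}$ be the annihilation operator of the field $d$ in the mode $v_{km}$, and set
\[
q_m=\frac{\pi m}g=p^{2/3}\frac{\pi m}K,\qquad\nu_{km}=\int\Phi^2v_{km}^2=p^{4/3}\big(\varphi(kh)^2+o(1)\big).
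\]
Consider the harmonic oscillator
\[
\frac{q_m^2}2d_{km}^*d_{km}+\frac{\nu_{km}}2\big(d_{km}^2+2d_{km}^*d_{km}+d_{km}^{*2}\big).
\]
Its lowest eigenvalue is $\frac12\big(\sqrt{\epsilon^2+2\epsilon\nu_{km}}-\epsilon-\nu_{km}\big)$ with $\epsilon=q_m^2/2$, and this equals $-J(q_m,\nu_{km})$. Its ground state is a squeezed vacuum, in which $d_{km}$ has mean zero.

Let $\Psi$ be the product of these ground states, the vacuum in the remaining modes of $d$, and the coherent state of $a$ with amplitude $\Phi$. Its components lie in $H^1$, and $a(x)\Psi=\Phi(x)\Psi$. In \eqref{E:Fock} we may thus replace $a$ and $a^*$ by $\Phi$. Terms involving two different modes of $d$ have mean zero. The last two terms in the last integral are nonnegative operators. It follows that
\[
\langle\Psi,H\Psi\rangle\le\int\Big(\frac12(\Phi')^2-\frac\kappa2\Phi^4\Big)-\sum_{k,m}J(q_m,\nu_{km}).
\]
Since $J(sq,s^2\nu)=s^2J(q,\nu)$, the sum over $k$ is a Riemann sum with mesh $h$, and
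\begin{equation}\label{E:Trial}
\limsup_{p\to\infty}\frac{\langle\Psi,H\Psi\rangle}{p^{5/3}}\le\int\Big(\frac12(\varphi')^2-\frac\theta2\varphi^4-\frac1K\sum_{m=1}^{K^2}J\Big(\frac{\pi m}K,\varphi^2\Big)\Big).
\end{equation}

\step{2} We fix the particle number. In the state $\Psi$, the variable $\calN$ is the sum of a Poisson variable of mean $p\int\varphi^2$ and $O(p^{1/3})$ independent occupation numbers of squeezed vacua. The ratios $\nu_{km}/q_m^2$ are bounded independently of $p$. So these occupation numbers have uniformly bounded exponential moments of some positive order. For small $s>0$,
\[
\E e^{s\calN}\le\exp\Big(p(e^s-1)\int\varphi^2+O(p^{1/3})\Big).
\]
Since $\int\varphi^2<1$, Chernoff's bound gives $\E[\calN^41_{\{\calN>p\}}]\to0$.

For large $p$ we have $\kappa\le1$. By Lemma \ref{L:Spec}(2), $H\ge E_p$ on the sectors with $\calN\le p$, and $H\ge-\calN^4$ on all sectors. As $E_p\le0$, we conclude that
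\[
\langle\Psi,H\Psi\rangle\ge E_p(\sqrt\kappa,1)-o(1).
\]
By \eqref{E:J}, the last term in the integrand of \eqref{E:Trial} is bounded by $c_0\varphi^3$ and converges to it as $K\to\infty$. The admissible functions $\varphi$ approximate the supremum in \eqref{E:Gamma}. This proves the upper bound in \eqref{E:Goal}.

\subsection{Uniformity in the coupling constants}

It suffices to consider sequences $(\alpha_p,\beta_p)$ along which $\theta_p=p^{2/3}\alpha_p^2/\beta_p^2$ converges in $[0,\infty]$. We drop the subscripts on $\alpha$ and $\beta$.

Suppose that the limit is finite. By scaling, we may take $\beta=1$. The energy $E_p$ is nonincreasing in $\alpha$. So the claim follows from \eqref{E:Goal}, \eqref{E:Scale} and continuity of $\Gamma$.

Suppose that the limit is infinite. Then $\Gamma_{\alpha,\beta}(p)\sim\alpha^4p^3/24$ by \eqref{E:Scale}. Test $H_e$ on $\prod_j\varphi(x_j)$ with $\int\varphi^2=1$. Since $\sum_{j<k}e_je_k=-p/2<0$, Lemma \ref{L:Gamma} gives
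\[
E_p(\alpha,\beta)\le-p\,\Gamma\big(1;\alpha^2(p-1),0\big)=-\alpha^4p(p-1)^2/24 .
\]
For the other direction, divide the kinetic energy between the two interactions in the proportions $1-\eta$ and $\eta$. By scaling, \eqref{E:McG}, and \eqref{E:Goal} with $\theta=0$,
\[
E_p(\alpha,\beta)\ge\frac{E_p(\alpha,0)}{1-\eta}+\frac{\beta^4E_p(0,1)}\eta\ge-\alpha^4p^3\Big(\frac1{24(1-\eta)}+\frac C{\eta\theta_p^2}\Big).
\]
Let $p\to\infty$ and then $\eta\to0$. Theorem \ref{T:Energy} is proved.\qed

\section{Proof of Theorem \ref{T:Tail}}\label{S:Tail}

The passage from moments to spatial maxima follows the scheme of \cite{CJK,Chen16}. In this section constants may depend on $t$ and $\beta$, and $\|\cdot\|_p$ is the $L^p(\Omega)$ norm.

\step{1} Put $a=\frac35(18\pi^4)^{-1/3}\beta^4t$ and $Z=\max(0,\log|u(t,0)|)$. By \eqref{E:53}, $\log\E e^{pZ}\sim ap^{5/3}$. Kasahara's Tauberian theorem \cite[Section 4.12]{BGT} states that if $Z\ge0$ and $\log\E e^{pZ}\sim ap^r$ as $p\to\infty$, with $r>1$, then
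\[
\log\PP(Z\ge s)\sim-\sup_{p>0}(ps-ap^r)\qquad\text{as }s\to\infty .
\]
In our case the supremum is $\frac25\big(\frac3{5a}\big)^{3/2}s^{5/2}=Is^{5/2}$. This proves \eqref{E:Tail}.

\step{2} For $s\le t$, the variable $u(s,0)$ has the law of the conditional expectation of $u(t,0)$ given the noise on $[t-s,t]\times\R$. Hence $\|u(s,0)\|_p\le\|u(t,0)\|_p$. The Burkholder--Davis--Gundy inequality, applied to the mild equation, then gives
\[
\|u(t,x)-u(t,y)\|_p\le C\sqrt p\,|x-y|^{1/2}\|u(t,0)\|_p,\qquad p\ge2 .
\]
Let $U=\max_{0\le x\le1}|u(t,x)|$. For $p\ge4$, dyadic chaining yields
\[
\|U\|_p\le\Big(1+C\sqrt p\sum_{n\ge0}2^{n/p-n/2}\Big)\|u(t,0)\|_p\le C\sqrt p\,\|u(t,0)\|_p .
\]
Thus $\log\E U^p\le(a+o(1))p^{5/3}$. By Markov's inequality,
\[
\PP(U\ge e^s)\le\exp\big(-(I-o(1))s^{5/2}\big).
\]
A union bound over unit intervals, and the Borel--Cantelli lemma along $R=2^n$, give the upper bound in \eqref{E:Max}.

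\step{3} Let $u^{(n)}(x)$ be the conditional expectation of $u(t,x)$ given the noise on $[0,t]\times[x-n,x+n]$. It is the value at $(t,x)$ of the solution driven by this restricted noise. Its second moment is given by \eqref{E:FK}, with collisions counted only inside $[x-n,x+n]$. Therefore, by the Cauchy--Schwarz inequality and \eqref{E:Crude},
\begin{align*}
\E|u(t,0)-u^{(n)}(0)|^2&=\E|u(t,0)|^2-\E|u^{(n)}(0)|^2\\
&\le\E_0\big[e^{A_t}1_{\{\max_{s\le t}|B_s^1|>n\}}\big]\le Ce^{-n^2/(4t)} .
\end{align*}
Fix $\varepsilon\in(0,1)$, and put $R=2^n$ and $s=\big((1-\varepsilon)I^{-1}\log R\big)^{2/5}$. By \eqref{E:Tail}, for large $n$,
\[
\PP\big(|u^{(n)}(0)|\ge e^s-1\big)\ge\PP\big(|u(t,0)|\ge e^s\big)-Ce^{-n^2/(4t)}\ge R^{-1+\varepsilon/2}.
\]
The variables $u^{(n)}(3nj)$, $0\le j\le R/(3n)$, are independent and identically distributed. It follows that
\[
\PP\Big(\max_{|x|\le R}|u(t,x)|<e^s-2\Big)\le\exp\Big(-\frac{R^{\varepsilon/2}}{3n}\Big)+CRe^{-n^2/(4t)} .
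\]
The right side is summable in $n$. The Borel--Cantelli lemma, monotonicity in $R$, and $\varepsilon\to0$ give the lower bound in \eqref{E:Max}. Theorem \ref{T:Tail} is proved.\qed

\end{document}
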